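\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\Lin}{\mathcal{L}_{\rm in}}
\newcommand{\Lout}{\mathcal{L}_{\rm out}}
\newcommand{\tloc}{\tau_{\rm loc}}

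\title{\sc Stability of Rapid Mixing for Dissipative State Preparation\\ and Quantum Gibbs Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a rapidly mixing quantum Markov process on a lattice still mixes rapidly when every local term of its generator is changed by a small amount that does not depend on the system size. We prove that it does, for translation-invariant systems in any dimension, in the two settings for which such processes are usually engineered. The first part treats processes with a pure fixed point and needs no further assumption. The second part treats Gibbs samplers of possibly non-commuting Hamiltonians, at any temperature at which they mix rapidly in diamond norm. For real samplers with detailed balance the trace norm suffices.

The perturbation may be coherent or dissipative, and it may break translation invariance and detailed balance. The perturbed process has a size-independent gap and a logarithmic mixing time. Its unique fixed point has a size-independent local condition number and obeys an area law without logarithmic correction.
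\end{abstract}

\section{Introduction}

Two of the main uses of engineered quantum Markov processes are the dissipative preparation of pure states \cite{VWC,Kraus} and the sampling of thermal states \cite{Metropolis,CKG}. In both, the generator is a sum of local terms, and one hopes for \emph{rapid mixing}, that is, convergence in a time polylogarithmic in the number of sites. In any implementation each of these terms will be slightly wrong. One would like to know that the faulty process is still useful.

Szehr and Wolf \cite{SW} bounded the displacement of a fixed point by a condition number times the norm of the perturbation, and bounded the condition number by the mixing time. On a lattice the norm of the perturbation grows with the volume, so they proposed to study generators and perturbations that are geometrically local. Cubitt, Lucia, Michalakis and P\'erez-Garc\'ia \cite{CLMP} then showed that, under rapid mixing, errors of size $\epsilon$ per site change local expectation values by $O(\epsilon)$. This leaves open whether the perturbed process has a unique fixed point and whether it converges in any reasonable time.

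The counterpart of the stability of the gap for Hamiltonians \cite{BHM} would be a pair of inequalities of the form
\begin{equation}\label{eq:target}
\|\cE^t-\cE^\infty\|_\diamond\le K|\Lambda|e^{-\gamma t},\qquad
\|\sigma_A-\sigma'_A\|_1\le K\sum_{x\in\Lambda}e^{-\theta d(x,A)}\|\cL_x-\cL'_x\|.
\end{equation}
Here $\cE^t$ is any weakly perturbed evolution on the lattice $\Lambda$, and $\sigma_A,\sigma'_A$ are the marginals on a region $A$ of the fixed points of two such evolutions, with local terms $\cL_x,\cL'_x$. Neither the constants nor the admissible error per site should depend on $\Lambda$.

This cannot hold in full generality. Monta\~n\`a-L\'opez, Roos, Stengele, Capel and Trivedi \cite{MRSCT} recently showed that arbitrarily weak local perturbations can destroy rapid mixing, and asked when it survives. They gave sufficient conditions for quasifree fermions, commuting generators, certain spin systems and generators controlled by functional inequalities. Dobrushin-type conditions \cite{MZ,RFA,BLMT,RF} give another route, but they ask for weak influence between sites or blocks, which is more than rapid mixing. For classical processes, stability is known for ferromagnetic Glauber dynamics \cite{CDR} and for one-dimensional automata with positive rates \cite{Berard}. Those proofs use couplings, which have no direct quantum analogue.

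We prove Eq.~\eqref{eq:target} for translation-invariant processes in every dimension, in both of the above applications, with rapid mixing as the only quantitative hypothesis. In Sec.~\ref{sec:fix} we introduce a local coefficient of ergodicity and show that one bound on it implies Eq.~\eqref{eq:target} and a strict area law. We then establish that bound whenever the fixed point is pure (Thm.~\ref{thm:pure}). In Sec.~\ref{sec:gibbs} we establish it for Gibbs samplers (Thm.~\ref{thm:gibbs}). There the role of a coupling is played by the bath: we show that the bath near a site acquires a copy of that site, and that a local observable certifies this.

\section{Preliminaries}

\subsection{Lattice systems and local generators}

We work on the torus $\Lambda_n=(\mathbb Z/n\mathbb Z)^D$ with the maximum distance $d$. The ball of radius $r$ around $x$ is $b_x(r)$, and $A^{+r}$ is the $r$-neighbourhood of $A$. A subset of $\mathbb Z^D$ that lies in a cube of side $m$ is regarded as a subset of every $\Lambda_n$ with $n\ge m$.

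Each site carries a fixed number of qubits, of total dimension $q$. A \emph{Pauli string on $A$} is a tensor product of Pauli matrices on the qubits in $A$. Averaging $U(\cdot)U^\dagger$ over these strings gives the channel $\cD_A$ that replaces $A$ by the maximally mixed state. States and observables may include a finite-dimensional ancilla, on which maps act trivially. We write $\cT^*$ for the dual of $\cT$, $\|\cdot\|_\diamond$ for the diamond norm, $S$ for the entropy and $I$ for the mutual information. Uhlmann's theorem, the gentle measurement lemma and the standard entropy inequalities can be found in \cite{Watrous}.

The \emph{truncation} $\cK^{x,r}$ of a map $\cK$ is the map on $b_x(r)$ obtained by preparing the other sites in the maximally mixed state, applying $\cK$ and tracing them out. We extend it by the identity on those sites and set $\cK^{x,-1}=0$. Truncation is linear, contracts the diamond norm and maps channels to channels. It therefore maps Lindbladians to Lindbladians. Fix $\mu>0$ and put
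\[
\|\cK\|_x:=\|\cK\|_\diamond+\sup_{r\in\mathbb N_0}e^{\mu r}\|\cK-\cK^{x,r}\|_\diamond .
\]
A \emph{local generator} is a sum $\cL=\sum_x\cL_x$ of Lindbladians, and its \emph{strength} is $\max_x\|\cL_x\|_x$. Thus exponential tails are allowed.

A \emph{translation-invariant family} consists of local generators $\cL^{(n)}$ on $\Lambda_n$, $n\ge n_0\ge3$, of strength at most $J$. The terms of $\cL^{(n)}$ are translates of each other, and
\[
\big\|(\cL_0^{(n)})^{0,r}-(\cL_0^{(m)})^{0,r}\big\|_\diamond\le Je^{-\mu r}\qquad\text{for }2r<m\le n .
\]
The translates of one fixed finite-range Lindbladian are an example. We write $\cT_n^t=e^{t\cL^{(n)}}$. The family is \emph{rapidly mixing} if each $\cL^{(n)}$ has a unique stationary state $\sigma_n$ and, for some $a\ge1$,
\begin{equation}\label{eq:RM}
\|\cT_n^t-\cT_n^\infty\|_{1\to1}\le\tfrac12\qquad\text{at }t=a\log^a n ,
\end{equation}
where $\cT_n^\infty(X)=\tr[X]\sigma_n$. An \emph{$\epsilon$-perturbation} is any local generator $\tL$ on $\Lambda_n$ with $\|\tL_x-\cL_x^{(n)}\|_x\le\epsilon\le1$ for all $x$. We write $\cE^t=e^{t\tL}$.

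Constants $C,c>0$ may change from line to line and never depend on the system size. A quantity is \emph{negligible in $m$} if it is $O(m^{-k})$ for every $k$, with constants depending only on the family. The symbol $\approx$ denotes a negligible difference, in trace norm for states and in operator norm for observables. Taking powers in Eq.~\eqref{eq:RM} shows that $\|\cT_m^t-\cT_m^\infty\|_{1\to1}$ is negligible in $m$ for
\[
t\ge t(m):=\log^{a+2}m .
\]

\subsection{Oscillations and light cones}

Following \cite{MZ,RFA}, we measure the dependence of an observable on the site $x$ by $\delta_x(O):=\max_P\|[P,O]\|$, where $P$ runs over the Pauli strings on $\{x\}$. Telescoping gives
\begin{equation}\label{eq:osc}
\|O-\cD_A O\|\le\sum_{y\in A}\delta_y(O).
\end{equation}
For a local generator let $\cL_{A,w}:=\sum_{x\in A^{+w}}\cL_x^{x,w}$, which acts on $A^{+2w}$. We need the Lieb--Robinson bound \cite{Poulin} in the following form.

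\begin{lemma}\label{lem:LR}
Let $\nu=\mu/4$. There are $C,v\ge1$ such that the following holds for all local generators $\cL$ of strength at most $J+1$.
\begin{enumerate}
\item[(a)] If $\cK$ is any map with $\cK^*(\1)=0$, and $r\ge-1$, then
\[
\|(\cK-\cK^{x,r})^*O\|\le C\|\cK\|_x\,e^{-\nu r}\sum_ye^{-\nu d(x,y)}\delta_y(O).
\]
\item[(b)] $\delta_x(e^{t\cL^*}O)\le\sum_yG_{xy}(t)\delta_y(O)$, where $G_{xy}(t)\ge0$ and $\sum_yG_{xy}(t)e^{\nu d(x,y)}\le e^{vt}$.
\item[(c)] If $2\|O\|\le\alpha$ and $\delta_y(O)\le\alpha e^{-\nu d(y,A)}$ for all $y$, then
\[
\|e^{t\cL^*}O-e^{t\cL_{A,w}^*}O\|\le C\alpha|A|e^{vt-\nu w/2}.
\]
This remains true if both evolutions are interrupted, any number of times, by the same channels acting on $A$ and on ancillas.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The increment $\cK^{x,j}-\cK^{x,j-1}$ acts on $b_x(j)$ and has diamond norm at most $C\|\cK\|_xe^{-\mu j}$. Its dual annihilates $\cD_{b_x(j)}O$. Apply Eq.~\eqref{eq:osc} and sum over $j>r$.

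(b) Let $O_t=e^{t\cL^*}O$ and $\nabla O=O-POP$ with $P$ on $\{x\}$. Since the semigroup is completely contractive, Duhamel's formula gives
\[
\|\nabla O_t\|\le\|\nabla O\|+\int_0^t\|[\nabla,\cL^*]O_s\|\,ds .
\]
Split every $\cL_z$ into increments. The commutator with the $j$-th one vanishes unless $x\in b_z(j)$, and it annihilates $\cD_{b_z(j)}O_s$. Hence the integrand is at most $\sum_yM_{xy}\delta_y(O_s)$ with $M_{xy}=Ce^{-\mu d(x,y)/3}$. By Gr\"onwall's lemma we may take $G(t)=e^{tM}$.

(c) By (b), $\delta_y(O_s)\le\alpha e^{vs-\nu d(y,A)}$. An interruption preserves this bound, because it increases neither the norm nor $\delta_y$ for $y\notin A$. By (a), $\|(\cL-\cL_{A,w})^*O_s\|\le C\alpha|A|e^{vs-\nu w/2}$. Duhamel's formula finishes the proof.
\end{proof}

Applying (b) to observables that act trivially on $b_x(r)$ gives, for every state $\rho$ and every Pauli string $P$ on $\{x\}$,
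\begin{equation}\label{eq:cone}
\|\tr_{b_x(r)}e^{t\cL}(\rho-P\rho P)\|_1\le2e^{vt-\nu r}.
\end{equation}
Part (c) lets us compare different tori. If $A^{+2w}$ lies in a cube of side $m\le n$, then every $\epsilon$-perturbation on $\Lambda_n$ satisfies
\begin{equation}\label{eq:transfer}
\|\tL_{A,w}-\cL^{(m)}_{A,w}\|_\diamond\le m^D(\epsilon+Je^{-\mu w}).
\end{equation}
This is a sum of termwise bounds, so it also holds if the same terms are omitted from both generators.

\begin{lemma}\label{lem:loc}
Let $w=\lceil\sqrt m\rceil$ and let $A^{+2w}$ lie in a cube of side $m\le n$. For every $\epsilon$-perturbation on $\Lambda_n$ and every state $\rho$, the marginals of $\cE^{t(m)}(\rho)$ and $\sigma_m$ on $A$ differ by at most $\epsilon m^Dt(m)$ plus a term negligible in $m$. In particular $(\sigma_n)_A\approx(\sigma_m)_A$.
\end{lemma}

\begin{proof}
Let $O$ be supported on $A$ with $\|O\|\le1$, and let $O'$ be its evolution under $\cL^{(m)}_{A,w}$ for time $t(m)$. On $\Lambda_m$, Lemma~\ref{lem:LR}(c) and rapid mixing give $O'\approx\tr[\sigma_mO]\1$. On $\Lambda_n$, Lemma~\ref{lem:LR}(c) and Eq.~\eqref{eq:transfer} show that $(\cE^{t(m)})^*O$ equals $O'$ up to the stated error. For the last claim take $\epsilon=0$ and $\rho=\sigma_n$.
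\end{proof}

\section{Stability of Fixed Points}\label{sec:fix}

\subsection{A local coefficient of ergodicity}

The bounds of \cite{SW} rest on the coefficient of ergodicity, which measures how well two arbitrary inputs of a channel can be told apart at the output. We restrict to inputs that differ at one site and define
\[
\tloc(\cT):=\sup_{x,P,\rho}\|\cT(\rho-P\rho P)\|_1 .
\]
Here $P$ is a Pauli string on $\{x\}$ and $\rho$ is a state of the lattice and an ancilla. By duality $\delta_x(\cT^*O)\le\tloc(\cT)\|O\|$. The next theorem is a finite-time criterion in the spirit of \cite{MS,RF}.

\begin{theorem}\label{thm:crit}
There is $c_0>0$, depending only on $D,q,J,\mu$, with the following property. Let $\cL$ be a local generator of strength at most $J+1$, let $\cT^t=e^{t\cL}$, and suppose that
\begin{equation}\label{eq:crit}
\tloc(\cT^T)\le c_0T^{-D}\qquad\text{for some }T\ge1 .
\end{equation}
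Then $\cL$ has a unique stationary state $\sigma$. There are $K,\gamma,\theta>0$, depending only on $T,D,q,J,\mu$, such that for all regions $A$ and all $t\ge0$:
\begin{enumerate}
\item[(i)] $\|\tr_{A^c}\circ(\cT^t-\cT^\infty)\|_\diamond\le K|A|e^{-\gamma t}$. In particular, the spectral gap of $\cL$ is at least $\gamma$.
\item[(ii)] For every local generator $\cL'$ and each of its stationary states $\sigma'$,
\[
\max\Big\{\|\sigma_A-\sigma'_A\|_1,\ \|\tr_{A^c}\circ(e^{t\cL'}-\cT^t)\|_\diamond\Big\}
\le K\sum_xe^{-\theta d(x,A)}\|\cL'_x-\cL_x\|_x .
\]
\item[(iii)] $I(A:A^c)_\sigma\le K|\partial A|$, where $\partial A$ is the set of sites with a neighbour on the other side of the cut between $A$ and $A^c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B=b_x(r)$ and write $O=(O-\cD_BO)+\cD_BO$. We treat the first term with Eq.~\eqref{eq:osc} and the second with Lemma~\ref{lem:LR}(b). This gives $\delta_x((\cT^T)^*O)\le\sum_yN_{xy}\delta_y(O)$, where $N_{xy}=\tloc(\cT^T)$ for $d(x,y)\le r$ and $N_{xy}=G_{xy}(T)$ otherwise. Choose $r=2(vT+2)/\nu$ and $2\theta=1/r\le\nu/2$. For small $c_0$,
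\[
\sum_yN_{xy}e^{2\theta d(x,y)}\le e(2r+1)^Dc_0T^{-D}+e^{vT-\nu r/2}\le\tfrac12 .
\]
Iterating, and using Lemma~\ref{lem:LR}(b) for the remaining time, we obtain with $\gamma=(\log2)/T$
\begin{equation}\label{eq:decay}
\delta_x(O_t)\le2e^{vT}e^{-\gamma t}\sum_ye^{-2\theta d(x,y)}\delta_y(O),\qquad O_t:=(\cT^t)^*O .
\end{equation}

(i) Let $O$ be supported on $A$ and an ancilla. By Eqs.~\eqref{eq:osc} and \eqref{eq:decay}, $\|O_t-\cD_{\Lambda_n}O_t\|\le C|A|e^{-\gamma t}\|O\|$. Define $\cT^\infty$ using any stationary state. Its dual fixes $\cD_{\Lambda_n}O_t$ and sends $O_t$ to $(\cT^\infty)^*O$. This proves (i), and with it uniqueness.

(ii) Suppose that $\|(\cL_x'-\cL_x)^*O\|\le\alpha_x\sum_ye^{-\nu d(x,y)}\delta_y(O)$ for all $O$. Duhamel's formula and Eq.~\eqref{eq:decay} give
\begin{equation}\label{eq:pert}
\|e^{t\cL'^*}O-O_t\|\le\int_0^t\|(\cL'-\cL)^*O_s\|\,ds\le C\sum_{x,y}\alpha_xe^{-2\theta d(x,y)}\delta_y(O).
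\end{equation}
Evaluating in $\sigma'$ and letting $t\to\infty$ gives the same bound for $|\tr[(\sigma-\sigma')O]|$. By Lemma~\ref{lem:LR}(a) we may take $\alpha_x=C\|\cL'_x-\cL_x\|_x$. Summing over $y\in A$ proves (ii).

(iii) Let $r_x=d(x,\partial A)$ and $\cL'_x=\cL_x^{x,r_x}$. No term of $\cL'$ crosses the cut, so $\cL'$ has a stationary state $\sigma'=\sigma'_A\otimes\sigma'_{A^c}$. Now Lemma~\ref{lem:LR}(a) allows $\alpha_x=Ce^{-\nu r_x}$, so that
\begin{equation}\label{eq:W1}
|\tr[(\sigma-\sigma')O]|\le C\sum_yp_y\delta_y(O),\qquad p_y:=\tfrac12e^{-\theta r_y}.
\end{equation}
It suffices to show $|S(\sigma_X)-S(\sigma'_X)|\le C|\partial A|$ for every region $X$. We smooth the two states, as in \cite{PW}, with the channel $\cN=\prod_{y\in X}((1-p_y)\id+p_y\cD_y)$. It applies a random Pauli string, so it changes the entropy of any state by at most the entropy of that string. This is at most
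\[
C\sum_yp_y\log(q^2/p_y)\le C|\partial A| .
\]
The state $\xi=\cN(\sigma'_X)$ is faithful and satisfies $p_y\cD_y\xi\le\xi\le q^2\cD_y\xi$. Operator monotonicity of the logarithm gives $\delta_y(\cN(\log\xi))\le\delta_y(\log\xi)\le2\log(q^2/p_y)$. By positivity of the relative entropy and Eq.~\eqref{eq:W1},
\[
S(\cN\sigma_X)-S(\cN\sigma'_X)\le-\tr[(\sigma_X-\sigma'_X)\cN(\log\xi)]\le C|\partial A| .
\]
The same holds with $\sigma$ and $\sigma'$ exchanged.
\end{proof}

We call a family \emph{stable} if there are $\epsilon_0,K,\gamma,\theta>0$ such that, for every $n$, every $\epsilon_0$-perturbation has a unique stationary state and satisfies (i)--(iii). This is the precise form of Eq.~\eqref{eq:target}.

To prove that a rapidly mixing family is stable, it is enough to find $T$ and $\epsilon_0$ such that Eq.~\eqref{eq:crit} holds for all $\epsilon_0$-perturbations on all large tori. Each of the finitely many remaining generators converges exponentially in diamond norm. It therefore satisfies Eq.~\eqref{eq:crit} strictly at some time, and so do its small perturbations.

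The difficulty with Eq.~\eqref{eq:crit} is that $\tloc$ allows \emph{global} measurements on an arbitrarily large lattice at a fixed time. Information about one input site may be invisible near that site and still be present in correlations with distant sites, as happens with a conserved parity. For the same reason $\tloc$ need not be continuous in the generator uniformly in $n$. We thus have to bound it by a local quantity.

\subsection{Pure fixed points}

\begin{theorem}\label{thm:pure}
Every rapidly mixing translation-invariant family whose stationary states are pure is stable.
\end{theorem}

\begin{proof}
Let $m$ be large, $n\ge m$, $t=t(m)$, $w=\lceil\sqrt m\rceil$ and $\epsilon\le e^{-m}$. Negligible means negligible in $m$. Fix $x$ and put $B=b_x(m/16)$, $B'=b_x(m/4)$ and $F=\Lambda_m\setminus B'$.

We first work on $\Lambda_m$. The pure state $\sigma_m$ is negligibly far from the evolution of a product state for time $t$. By Lemma~\ref{lem:LR}(c), its marginal on $B\cup F$ may be computed with $\cL^{(m)}_{B\cup F,w}$. This is a sum of two generators with disjoint supports, so
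\[
(\sigma_m)_{B\cup F}\approx(\sigma_m)_B\otimes(\sigma_m)_F .
\]
By Uhlmann's theorem there are an isometry $u$ from $B'\setminus B$ to two registers $G_1G_2$, and pure states $\phi$ on $BG_1$ and $\phi'$ on $G_2F$, with $u\sigma_mu^\dagger\approx\phi\otimes\phi'$. Hence the observable $u^\dagger(\phi\otimes\1)u$, which is supported on $B'$, has expectation $\approx1$ in $\sigma_m$.

Now let $\rho$ be any state of $\Lambda_n$ and an ancilla, and let $\xi=\cE^t(\rho)$. By Lemma~\ref{lem:loc} the same observable has expectation $\approx1$ in $\xi$. Since $\phi$ has rank one, the gentle measurement lemma gives
\[
u\xi u^\dagger\approx\phi\otimes\tr_{G_1}\big[u\,(\tr_B\xi)\,u^\dagger\big].
\]
So the global state $\xi$ is determined by $\tr_B\xi$ up to a negligible error. The same is true of $\xi'=\cE^t(P\rho P)$ for $P$ on $\{x\}$. By Eq.~\eqref{eq:cone}, $\tr_B\xi\approx\tr_B\xi'$, and hence $\xi\approx\xi'$. Thus $\tloc(\cE^t)$ is negligible, uniformly in $n$, and Eq.~\eqref{eq:crit} holds once $m$ is large.
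\end{proof}

The proof works for any local dimension if Pauli matrices are replaced by Weyl operators. The perturbed fixed point is in general mixed. Already for $\epsilon=0$, the theorem improves a polylogarithmic mixing time to $O(\log n)$. For translation-invariant families it also removes the logarithmic correction from the area law for pure fixed points in \cite{BCLMP}.

\section{Quantum Gibbs samplers}\label{sec:gibbs}

\subsection{The stability theorem}

Let $H$ be the sum over $\Lambda_n$ of the translates of a fixed finite-range interaction. We absorb the inverse temperature into $H$, so that $\sigma=\sigma_n=e^{-H}/\tr e^{-H}$. Put $\Gamma^z(X)=\sigma^{z/2}X\sigma^{z/2}$ and $\Gamma=\Gamma^1$. If a Lindbladian $\cK$ annihilates $\sigma$, then its \emph{time reversal} $\cK^\sharp:=\Gamma\cK^*\Gamma^{-1}$ is again such a Lindbladian. KMS detailed balance means $\cK^\sharp=\cK$.

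We call the first and third Pauli matrices of a single qubit \emph{elementary}. A translation-invariant family is a \emph{Gibbs sampler} if, after enlarging $J$ and $a$ if necessary, the following holds for all $n$ and $x$.
\begin{enumerate}
\item[(G1)] $\cL_x(\sigma)=0$ and $\|\cL_x^\sharp\|_x\le J$.
\item[(G2)] The jump operators $L_{x,j}$ of $\cL_x$ approximately span the elementary Paulis at $x$. That is, for each such $P$ and $0<\eta\le\frac12$ there are coefficients $c_j$ with
\[
\Big\|P-\sum_jc_jL_{x,j}\Big\|\le\eta,\qquad\Big(\sum_j|c_j|^2\Big)^{1/2}\le\exp\big(a\log^a(2/\eta)\big).
\]
\end{enumerate}
The index $j$ may be continuous. We also take $J$ so large that $\pm i[H,\cdot\,]$ has strength at most $J$. The commutator series \cite{BR} provides $0<s_0<\frac12$ such that every Pauli string $P$ on one site satisfies
\begin{equation}\label{eq:analytic}
\|\sigma^{-s}P\sigma^{s}\|\le2\qquad\text{for }|s|\le s_0 .
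\end{equation}

\begin{theorem}\label{thm:gibbs}
Every Gibbs sampler that satisfies Eq.~\eqref{eq:RM} in diamond norm is stable. If the sampler satisfies KMS detailed balance and is real, meaning $\cL(X^{\mathsf T})=\cL(X)^{\mathsf T}$ for the transpose in the computational basis, then Eq.~\eqref{eq:RM} suffices as it stands.
\end{theorem}

\begin{remark}
The theorem applies to the following processes.

(i) The sampler of Chen, Kastoryano and Gily\'en \cite{CKG} with single-site Pauli couplings. Its terms satisfy KMS detailed balance and have exponential tails \cite{RFA,CR}. Its jumps are $g(\omega)^{1/2}\hat P(\omega)$, where $\hat P$ is a Gaussian-filtered Fourier transform of $e^{iHt}Pe^{-iHt}$ and the weight satisfies $g(\omega)\ge e^{-C(1+\omega^2)}$. The integral $\int\hat P(\omega)\,d\omega$ is a fixed nonzero multiple of $P$. A contour shift and Eq.~\eqref{eq:analytic} give $\|\hat P(\omega)\|\le Ce^{-s_0|\omega|}$. Cutting the integral at $|\omega|=C\log(2/\eta)$ proves (G2).

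On chains this sampler mixes rapidly at every temperature \cite{CD}, also in diamond norm \cite{GGW}. A ring becomes a chain of twice the interaction range when its sites are reordered. So for $D=1$ the sampler is stable at every positive temperature.

(ii) Davies generators of commuting Hamiltonians, with couplings that include the elementary Paulis and with positive rates. For example, the Davies dissipator of the two-dimensional toric code is real and mixes rapidly at every positive temperature \cite{Stengele}. It is therefore stable.

(iii) For $H=0$, any translation-invariant finite-range Hamiltonian dynamics together with depolarizing noise of any positive rate. Here $\cL_x^\sharp=\cL_x^*$. By strong subadditivity, the relative entropy between $\rho$ and $\cD_{\Lambda_n}\rho$ decays at the noise rate, which gives rapid mixing in diamond norm. Hence sufficiently weak non-unital noise cannot destroy rapid mixing.
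\end{remark}

A mixed marginal does not determine how a region is correlated with the rest of the lattice, so the proof of Thm.~\ref{thm:pure} does not carry over. We show instead that the \emph{bath} can reproduce the action of $P$, which forces the system to forget it. Secs.~\ref{sec:bath} and \ref{sec:witness} prove this for inputs that are locally in equilibrium. Secs.~\ref{sec:return} and \ref{sec:final} reduce arbitrary inputs to that case.

\subsection{Entropy production and the bath}\label{sec:bath}

For a channel $\cC$ define a state $\omega_\cC$ on its input and output by
\[
\tr[\omega_\cC(X\otimes Y^{\mathsf T})]=\tr[Y\,\cC(\Gamma X)].
\]
Up to complex conjugation, it arises by sending half of a purification of $\sigma$ through $\cC$. Let $I(\cC)$ be its mutual information. Operators on the input are extended by $\1$ on the output, and for such an operator $X$ we define the seminorm
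\[
\Delta_\cC(X):=\big\|[X,\omega_\cC^{1/2}\sigma^{-1/2}]\,\sigma^{1/2}\big\|_2 .
\]

\begin{lemma}\label{lem:bath}
Let $V$ be a Stinespring isometry of $\cC$ and $P$ a Pauli string. For a contraction $Q$ on the environment put $Z=\1-\Rea(PV^\dagger QV)$, where $\Rea$ denotes the Hermitian part.
\begin{enumerate}
\item[(a)] $\|\cC(\rho-P\rho P)\|_1\le\sqrt{8\tr[\rho Z]}$ for every state $\rho$, possibly with an ancilla.
\item[(b)] $Q$ can be chosen such that $\tr[\sigma Z]=\Delta_\cC(P)^2/2$. Moreover, $\Delta_\cC(X)\le2\|X\|$ for all $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\varphi$ purify $\rho$. By Uhlmann's theorem the fidelity $f$ of the two outputs satisfies $f\ge|\langle VP\varphi,QV\varphi\rangle|\ge1-\tr[\rho Z]$. Their distance in trace norm is at most $2\sqrt{1-f^2}\le\sqrt{8(1-f)}$.

(b) Let $V_0\psi=\sum_i\omega_\cC^{1/2}(\sigma^{-1/2}\psi\otimes|i\rangle)\otimes|i\rangle$. Then $V_0^\dagger(\1\otimes\1\otimes Y)V_0=\cC^*(Y)$. So $V_0$ is a Stinespring isometry of $\cC$ whose environment is formed by the first two factors. With $X_1=X\otimes\1\otimes\1$ we have
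\[
\Delta_\cC(X)=\|(X_1V_0-V_0X)\sigma^{1/2}\|_2 .
\]
This proves both claims for $V_0$, with $Q=P_1$. In general $V=uV_0$ and $u^\dagger V=V_0$ for a partial isometry $u$ between the environments, and we take $Q=uP_1u^\dagger$.
\end{proof}

The next lemma says that $\Delta_\cC$ is small on the jump operators whenever further evolution loses little information. Its first step is the comparison between entropy production and square-root energy of Gao and Wang \cite[Thm.~5.1]{GW}, of which we include a short proof. Its second step is a version of the known integral formula for KMS Dirichlet forms \cite{VW,CR}. Small dissipation has been used to obtain local recovery in \cite{CR,BCV}. We write $X(u)=\sigma^{iu}X\sigma^{-iu}$.

\begin{lemma}\label{lem:EP}
Let $\cK$ be a Lindbladian with jump operators $L_j$ and $\cK(\sigma)=0$. For $\cC_s=\cC\circ e^{s\cK}$,
\[
I(\cC)-I(\cC_h)\ge\frac12\int_0^hds\sum_j\int_{\mathbb R}\frac{\Delta_{\cC_s}(L_j(u))^2}{\cosh2\pi u}\,du .
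\]
\end{lemma}

\begin{proof}
We have $\omega_{\cC_s}=(e^{s\cK^\sharp}\otimes\id)\omega_\cC$, and both marginals are constant in $s$. By continuity we may assume that $\omega_\cC$, and hence every $\omega_{\cC_s}$, is faithful. It then suffices to bound the derivative at $s=0$. With $\omega=\omega_\cC$ it is given by
\[
\Pi:=-\tfrac{d}{ds}I(\cC_s)\big|_{s=0}=-\tr[\cK^\sharp(\omega)(\log\omega-\log\sigma)] .
\]

Consider $f_s(z)=\tr[\omega^{1-z}\,\Gamma^ze^{s\cK^{\sharp*}}\Gamma^{-z}(\omega^z)]$ on the strip $0\le\Rea z\le1$. On the left boundary $|f_s|\le1$, since $e^{s\cK^{\sharp*}}$ contracts the operator norm. On the right boundary $|f_s|\le1$, since $\Gamma e^{s\cK^{\sharp*}}\Gamma^{-1}=e^{s\cK}$ contracts the trace norm. So $|f_s|\le1=f_0$ on the strip, and $g=-\Rea\,\partial_sf_s|_{s=0}$ is harmonic and nonnegative there. Along the real axis $g(0)=0$ and $g'(0)=\Pi$. Harnack's inequality in the disc of radius $\frac12$ around $\frac12$ gives $g(x)\ge\frac{x}{1-x}g(\frac12)$ for $0<x<\frac12$. Hence
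\[
\Pi\ge g(\tfrac12)=-\tr[\Gamma(Y)\cK^*(Y)],\qquad Y:=\Gamma^{-1/2}(\omega^{1/2}).
\]

Next let $Y_z=\sigma^zY\sigma^{-z}$ and $F(z)=-\Rea\tr[\Gamma(Y_z)\cK^*(Y_z)]$. This is a bounded harmonic function on $|\Rea z|\le\frac14$. The Lindblad form and $\cK(\sigma)=0$ give, for every $X$,
\[
-\Rea\tr[\sigma X^\dagger\cK^*(X)]=\frac12\sum_j\|[L_j,X]\sigma^{1/2}\|_2^2 .
\]
For $\Rea z=-\frac14$ we have $\Gamma(Y_z)=Y_z^\dagger\sigma$, so this identity with $X=Y_z^\dagger$ shows $F(z)\ge0$. For $z=\frac14-iu$ we have $\Gamma(Y_z)=\sigma Y_z^\dagger$ and $Y_z=\sigma^{-iu}\omega^{1/2}\sigma^{-1/2}\sigma^{iu}$. The identity then gives $F(z)=\frac12\sum_j\Delta_\cC(L_j(u))^2$. Finally, $F(0)=g(\frac12)$ is the integral of $F$ over both boundary lines against the Poisson kernel $1/\cosh2\pi u$.
\end{proof}

\subsection{A local witness}\label{sec:witness}

From now on we assume the hypotheses of Thm.~\ref{thm:gibbs}. Let $R$ be a large integer, to be fixed at the very end, and set
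\[
\eta=\exp\big(-\log^{1/(2a)}R\big),\qquad t_3=2\lceil t(2R)\rceil+1 .
\]

\begin{proposition}\label{prop:witness}
For every elementary Pauli $P$ at a site $y$ there is an observable $0\le Z_P\le2$, supported in $b_y(R)$, with $\tr[\sigma_{20R}Z_P]\le\eta$ and the following property. For all $n\ge20R$, all $e^{-R}$-perturbations on $\Lambda_n$ and all states $\rho$,
\[
\|\cE^{t_3}(\rho-P\rho P)\|_1\le\sqrt{8\tr[\rho Z_P]}+1/R .
\]
\end{proposition}

\begin{proof}
Negligible means negligible in $R$. In the first three steps we work on $\Lambda_R$, with $\sigma=\sigma_R$. Put $N=R^D$, $h=N^{-4}$, $w=\lceil\sqrt R\rceil$ and $t_0=t_3-1$. Let $\Omega$ be a cube of side $R-10w$, so that $|\Omega^c|\le CNR^{-1/2}$. Split the generator into $\Lin=\sum_{x\in\Omega}\cL_x$ and the remainder $\Lout$.

Let $\cV$ be an isometric dilation of $e^{h\Lout}$, and count its ancilla as part of the \emph{output}. Define
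\[
\cC_k=(e^{h\Lin}\circ\cV)^k ,
\]
with a new ancilla for each use of $\cV$. The environment of $\cC_k$ then consists only of the baths attached to $\Omega$. We compare entropy production in the volume with the flow through the boundary, as in Holley's free energy method \cite{Holley}.

\emph{Step 1: the ancillas carry little entropy.} On input $\sigma$ the system stays in the state $\sigma$. So each ancilla has the entropy $S_0$ of $e^{h\Lout}(\Psi)$, where $\Psi$ purifies $\sigma$. Take $r=O(\log R)$ with $Je^{-\mu r}\le N^{-3}$. Then
\[
\Big\|e^{h\Lout}(\Psi)-\Psi-h\sum_{x\notin\Omega}\cL_x^{x,r}(\Psi)\Big\|_1\le ChN^{-2}.
\]
The subtracted operator is supported on the span of the vectors $O|\Psi\rangle$ with $O$ supported in a ball of radius $r$. This span has dimension $e^{\polylog R}$. The state $e^{h\Lout}(\Psi)$ has weight at most $ChN^{-2}$ outside the span, and weight at most $hJ|\Omega^c|$ orthogonal to $|\Psi\rangle$. Pinch it with respect to $|\Psi\rangle$, the rest of the span, and the complement of the span, which has dimension at most $q^{2N}$. Since pinching does not decrease entropy,
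\[
S_0\le hNR^{-1/2}\polylog R .
\]

\emph{Step 2: little information survives.} We claim that $I(\cT_R^{t_0})\le CNR^{-1/2}$. Under rapid mixing in diamond norm, this quantity is even negligible by Fannes' inequality.

For a real sampler with detailed balance, $\omega_{\cT_R^{t_0}}=(\cT_R^{t_0/2}\otimes\cT_R^{t_0/2})(\omega_{\id})$. By Lemma~\ref{lem:LR}(c), its marginal on the two copies of $\Omega$ may be computed with two copies of $\cL_{\Omega,w}$. These fit side by side into $\Lambda_{2R}$. By Lemma~\ref{lem:LR}(c), Eq.~\eqref{eq:transfer} and rapid mixing on $\Lambda_{2R}$, the marginal depends only negligibly on the input. Comparing with a product input shows that it is negligibly far from a product state. The two copies of $\Omega^c$ add at most $4|\Omega^c|\log q$ to the mutual information, and the claim follows.

For Lindbladians $\cK,\cK'$ we have the Trotter bound
\begin{equation}\label{eq:trotter}
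\|e^{h\cK}e^{h\cK'}-e^{h(\cK+\cK')}\|_\diamond\le\tfrac12h^2\|[\cK,\cK']\|_\diamond .
\end{equation}
Let $k_0=t_0/h$. Once the ancillas are discarded, $\cC_{k_0}$ is therefore within $Ct_0N^{-2}$ of $\cT_R^{t_0}$. Discarding an ancilla lowers the mutual information by at most $2S_0$. With Fannes' inequality we get
\[
I(\cC_{k_0})\le I(\cT_R^{t_0})+1+2k_0S_0\le NR^{-1/2}\polylog R .
\]

\emph{Step 3: some site is known to the bath.} We have $\cC_{k+1}=\cC_k\circ e^{h\Lin}\circ\cV$. By Lemma~\ref{lem:EP}, precomposition with $e^{h\Lout}$ does not increase $I$. Hence $I(\cC_{k+1})\le I(\cC_k\circ e^{h\Lin})+2S_0$, and
\[
\sum_{k=k_0}^{k_0+1/h-1}\big(I(\cC_k)-I(\cC_k\circ e^{h\Lin})\big)\le I(\cC_{k_0})+\frac{2S_0}h\le NR^{-1/2}\polylog R .
\]
Apply Lemma~\ref{lem:EP} with $\cK=\Lin$ to each summand. The time integrals have total length one, and $|\Omega|\ge N/2$. So there are $k\le t_3/h$, $s\in[0,h]$ and $x_0\in\Omega$ such that $\cC:=\cC_k\circ e^{s\Lin}$ satisfies
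\[
\sum_j\int_{\mathbb R}\frac{\Delta_\cC(L_{x_0,j}(u))^2}{\cosh2\pi u}\,du\le R^{-1/3}.
\]
Pick $u\in[0,\eta]$ with $\sum_j\Delta_\cC(L_{x_0,j}(u))^2\le CR^{-1/3}/\eta$. Let $P$ be an elementary Pauli at $x_0$ and take the coefficients $c_j$ from (G2). Their $\ell^2$-norm and $1/\eta$ are both $R^{o(1)}$. Since $\|P-P(u)\|\le C\eta$, we have $\|P-\sum_jc_jL_{x_0,j}(u)\|\le C\eta$. Lemma~\ref{lem:bath}(b) and the Cauchy--Schwarz inequality give
\[
\Delta_\cC(P)\le C\eta+R^{-1/6+o(1)}\le C\eta .
\]

\emph{Step 4: the witness is local.} Let $\Lin^\circ=\sum_{x\in\Omega}\cL_x^{x,w}$, which acts on $A=\Omega^{+w}$ and differs negligibly from $\Lin$. Two channels at diamond distance $\delta$ have Stinespring isometries with a common environment at distance at most $\sqrt\delta$ \cite{KSW}. Choose such pairs for $e^{h\Lin},e^{h\Lin^\circ}$ and for $e^{s\Lin},e^{s\Lin^\circ}$. The second isometry of each pair acts only on $A$, because all Kraus operators of its channel do.

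The first isometries, together with $\cV$, form a Stinespring isometry $V$ of $\cC$. Take $Q$ from Lemma~\ref{lem:bath}(b). Since $Q$ does not act on the ancillas of $\cV$, the operator $V^\dagger QV$ is the evolution of $Q$ under $\Lout$ for time $kh$, interrupted by the first isometries. There are only polynomially many interruptions, so replacing them by the second isometries causes a negligible error. By Lemma~\ref{lem:LR}(c) we may then also replace $\Lout$ by $(\Lout)_{A,w}$. The result is a contraction $X\approx V^\dagger QV$ supported on $\Omega^{+3w}$. Put
\[
Z_P=\1-\Rea(PX).
\]
Then $\tr[\sigma_RZ_P]\le C\eta^2$. Lemma~\ref{lem:loc} with $m=R$ gives $\tr[\sigma_{20R}Z_P]\le\eta$.

\emph{Step 5: the witness works for the perturbed process.} Translate the construction so that $x_0=y$. On $\Lambda_n$ let $\tL_{\rm out}=\sum_{x\notin\Omega}\tL_x$ and
\[
\widetilde\cC=\big(e^{h\Lin^\circ}e^{h\tL_{\rm out}}\big)^k\circ e^{s\Lin^\circ}.
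\]
Dilate $\widetilde\cC$ by an isometry $\widetilde V$ that uses the second isometries of Step 4 for the factors generated by $\Lin^\circ$. Then $Q$ acts on its environment. Lemma~\ref{lem:LR}(c) and Eq.~\eqref{eq:transfer} give $\widetilde V^\dagger Q\widetilde V\approx X$. By Lemma~\ref{lem:bath}(a), $\|\widetilde\cC(\rho-P\rho P)\|_1$ is at most $\sqrt{8\tr[\rho Z_P]}$ plus a negligible term.

Because the tails decay exponentially, $\|[\Lin^\circ,\tL_{\rm out}]\|_\diamond\le CN^2$ uniformly in $n$. Also $\Lin^\circ+\tL_{\rm out}$ differs negligibly from $\tL$. So Eq.~\eqref{eq:trotter} gives $\|\widetilde\cC-\cE^{kh}\|_\diamond\le Ct_3N^{-2}$. Since $kh\le t_3$ and further evolution contracts the trace norm, the proposition follows.
\end{proof}

\subsection{Return to equilibrium}\label{sec:return}

We next show that a local disturbance of the Gibbs state heals in a time set by the size of the disturbance, far below the mixing time of the torus. We use two known results about a partition of the lattice into regions $A,M,F$. Chen and Rouz\'e \cite[Cor.~III.2]{CR} proved that the Gibbs state of a finite-range qubit Hamiltonian satisfies, at any temperature and for $d(A,F)\ge C$,
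\begin{equation}\label{eq:CR}
I(A:F|M)_\sigma\le C|A||F|\exp\big(C\min(|A|,|F|)-c\,d(A,F)\big).
\end{equation}
Fawzi and Renner \cite{FR} proved that for any state $\sigma$ there is a channel $\cG$ from $M$ to $MF$ with $\|\cG(\sigma_{AM})-\sigma\|_1\le2\sqrt{I(A:F|M)_\sigma}$. Put
\[
\ell=\lceil\log^{a+3}R\rceil,\qquad p=4D+2 .
\]

\begin{proposition}\label{prop:return}
There is a time $t_2$ with $\log^2\ell\le t_2\le\log^{a+3}\ell$ such that every unitary $U$ supported in a ball $B$ of radius $\ell$ satisfies
\[
\|\cT_{20R}^{t_2}(U\sigma_{20R}U^\dagger)-\sigma_{20R}\|_1\le\ell^{-p}.
\]
\end{proposition}

\begin{proof}
Negligible now means negligible in $\ell$. Let $\lambda=\ell^{2(p+D+1)}$, $r=\lambda^2$, $m=r^{D+1}$ and $t_2=t(m)$.

We first show, on either of the tori $\Lambda_m$ and $\Lambda_{20R}$, that only the terms near $B$ matter. Define
\[
U_\lambda=\sqrt{\lambda/\pi}\int e^{-\lambda u^2}U(u)\,du,\qquad
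W=\sigma^{-1/2}U_\lambda\sigma^{1/2}=\sqrt{\lambda/\pi}\int e^{-\lambda(u-i/2)^2}U(u)\,du .
\]
Since $\|[H,U]\|\le C\ell^D$, we have $\|U-U_\lambda\|\le C\ell^{-p-1}$. The observable $f=WW^\dagger$ satisfies $\Gamma f=U_\lambda\sigma U_\lambda^\dagger$ and $\|f\|\le e^{\lambda/2}$. Lemma~\ref{lem:LR}(b) for the Hamiltonian flow gives $\delta_y(f)\le Ce^{\lambda/2}e^{-\nu d(y,B)}$.

Let $\cL'=\sum_{z\in B^{+r}}\cL_z$. By (G1), $e^{t\cL}\Gamma=\Gamma e^{t\cL^{\sharp*}}$, and likewise for $\cL'$. The local generators $\cL^\sharp$ and $\cL'^\sharp$ have the same truncation $(\cL^\sharp)_{B,r}$. Using $\|\Gamma X\|_1\le\|X\|$ and Lemma~\ref{lem:LR}(c),
\[
\|(e^{t_2\cL}-e^{t_2\cL'})\Gamma f\|_1\le C|B|e^{\lambda/2+vt_2-\nu r/2},
\]
which is negligible. So is $\|\cL'-\cL_{B,r}\|_\diamond$, and by Eq.~\eqref{eq:transfer} so is the dependence of $\cL_{B,r}$ on the torus. Let $\cM(\rho)=\exp(t_2\cL^{(m)}_{B,r})(U\rho U^\dagger)$, a channel on $A=B^{+2r}$. We have shown that
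\begin{equation}\label{eq:M}
\|\cT_j^{t_2}(U\sigma_jU^\dagger)-\cM(\sigma_j)\|_1\le C\ell^{-p-1}\qquad\text{for }j\in\{m,20R\}.
\end{equation}

Rapid mixing on $\Lambda_m$ now gives $\|\cM(\sigma_m)-\sigma_m\|_1\le C\ell^{-p-1}$. Let $B'$ be the ball of radius $m/4$ concentric with $B$, and write $\sigma=\sigma_{20R}$. By Lemma~\ref{lem:loc}, $\sigma_{B'}\approx(\sigma_m)_{B'}$, so $\|\cM(\sigma_{B'})-\sigma_{B'}\|_1\le C\ell^{-p-1}$.

Put $M=B'\setminus A$ and $F=\Lambda_{20R}\setminus B'$. Then $|A|\le Cr^D$, $\log|F|\le\ell$ and $d(A,F)\ge r^{D+1}/5$, so the right side of Eq.~\eqref{eq:CR} is negligible. Thus $\sigma\approx\cG(\sigma_{B'})$ for a channel $\cG$ that does not act on $A$ and so commutes with $\cM$. It follows that $\|\cM(\sigma)-\sigma\|_1\le C\ell^{-p-1}$. Together with Eq.~\eqref{eq:M} this proves the claim.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:gibbs}}\label{sec:final}

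Let $n\ge20R$, $\epsilon\le e^{-R}$, $\sigma=\sigma_{20R}$, $t_1=t(20R)$ and $T=t_1+t_2+t_3$. Then $T\le\ell$ for large $R$. We will show that
\begin{equation}\label{eq:goal}
\tloc(\cE^T)\le\ell^{-D-1}\polylog\ell ,
\end{equation}
which implies Eq.~\eqref{eq:crit} once $R$ is large enough.

We use the following observation twice. Let $\cT$ be a channel and $\xi,\xi'$ states. Every Pauli string on a region $B$ is, up to a phase, a product of at most $C|B|$ elementary Paulis. Passing from $\xi$ to $\xi'$ via $\cD_B\xi$ and $\cD_B\xi'$, and telescoping, gives
\begin{equation}\label{eq:path}
\|\cT(\xi-\xi')\|_1\le\|\tr_B(\xi-\xi')\|_1+C|B|\max_{\chi,P}\|\cT(\chi-P\chi P)\|_1 .
\end{equation}
Here $P$ runs over the elementary Paulis in $B$, and $\chi$ over the conjugates of $\xi$ and $\xi'$ by Pauli strings on $B$.

\emph{First period.} Take two inputs related by a Pauli string on $\{x\}$, and let $\xi,\xi'$ be their images under $\cE^{t_1}$. By Lemma~\ref{lem:loc}, the marginals of both on $b_x(3R)$ are negligibly far from that of $\sigma$. By Eq.~\eqref{eq:cone}, $\tr_B\xi\approx\tr_B\xi'$ for $B=b_x(\ell)$. By Eq.~\eqref{eq:path} it therefore suffices to prove
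\begin{equation}\label{eq:goal2}
\|\cE^{t_3}(\zeta-\zeta')\|_1\le\ell^{-2D-1}\polylog\ell,\qquad
\zeta=\cE^{t_2}(\chi),\quad\zeta'=\cE^{t_2}(P\chi P),
\end{equation}
for $\chi$ and $P$ as in that equation.

\emph{Second period.} Let $y\in B$ be the site of $P$ and let $b=b_y(t_2^2)$. By Eq.~\eqref{eq:cone}, $\|\tr_b(\zeta-\zeta')\|_1$ is negligible in $\ell$.

Both states are also locally in equilibrium again. Let $O$ be supported on $b_x(2R)$ with $\|O\|\le1$. By Lemma~\ref{lem:LR}(c) and Eq.~\eqref{eq:transfer}, $(\cE^{t_2})^*O$ and $(\cT_{20R}^{t_2})^*O$ are negligibly far from a common observable on $b_x(3R)$. On that ball, each of $\chi$ and $P\chi P$ agrees up to a negligible error with $U\sigma U^\dagger$, for some Pauli string $U$ on $B$. By Prop.~\ref{prop:return}, the marginals of $\zeta$ and $\zeta'$ on $b_x(2R)$ are thus within $2\ell^{-p}$ of that of $\sigma$.

The gain over the first period is that the two states now differ on a much smaller region, of size $|b|\le(\log\log R)^C$.

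\emph{Third period.} Let $U$ be a Pauli string on $b$ and $0\le Z\le\1$. By Eq.~\eqref{eq:analytic}, $\|\sigma^{-s_0}U\sigma^{s_0}\|\le2^{|b|}$. The H\"older and Araki--Lieb--Thirring inequalities give
\[
\|Z^{1/2}U\sigma^{1/2}\|_2\le\|Z^{1/2}\sigma^{s_0}\|_{1/s_0}\,\|\sigma^{-s_0}U\sigma^{s_0}\|\le2^{|b|}\tr[\sigma Z]^{s_0}.
\]
Let $P'$ be an elementary Pauli in $b$ and apply this to $Z=Z_{P'}/2$, which is supported in $b_x(2R)$. We obtain
\[
\tr[U\zeta U^\dagger Z_{P'}]\le2\cdot4^{|b|}\eta^{2s_0}+4\ell^{-p}\le5\ell^{-p},
\]
because $\log(1/\eta)$ is a power of $\log R$, while $|b|$ and $\log\ell$ are at most powers of $\log\log R$. The same bound holds for $\zeta'$. Now Eq.~\eqref{eq:path} for the region $b$ and Prop.~\ref{prop:witness} yield
\[
\|\cE^{t_3}(\zeta-\zeta')\|_1\le C|b|\,\ell^{-p/2}.
\]
Since $p/2=2D+1$, this is Eq.~\eqref{eq:goal2}. It implies Eq.~\eqref{eq:goal}, and Thm.~\ref{thm:crit} completes the proof.\qed

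\section{Outlook}

We have shown that, for dissipative preparation of pure states and for Gibbs sampling, rapid mixing extends to a neighbourhood of the generator whose radius does not depend on the system size. Throughout this neighbourhood the perturbation bounds of \cite{SW} hold in a local form with size-independent constants. The fixed points in it are in general neither pure nor thermal.

We have not optimized the threshold $\epsilon_0$, and the one obtained in Thm.~\ref{thm:gibbs} is very small. For a given model, a direct estimate of $\tloc$ should do much better. We have also assumed that the unperturbed process is translation invariant. For Gibbs samplers this is used in an essential way, since Step 3 in the proof of Prop.~\ref{prop:witness} finds a good site by averaging.

Two questions remain open. We do not know whether rapid mixing in trace norm suffices for all Gibbs samplers. Nor do we know whether a translation-invariant process with a unique fixed point is stable when that fixed point is neither pure nor thermal.

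\end{document}
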